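\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}

\title[Fractional $p$-Laplace systems]{Gradient regularity and singular solutions of fractional $p$-Laplace systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fractional $p$-Laplace system with kernel $\|x-y\|^{-n-sp}$, where $\|\cdot\|$ is a smooth norm. We prove that fractional $p$-harmonic maps into $\R^N$ are locally Lipschitz and $C^{1,\alpha}$ if $s<\frac12$ and $p>\frac{2n+2}{1-2s}$, and also for every $p>2$ if $s$ is small. We then show that Uhlenbeck's theorem does not extend to the whole class. For large $p$ and every $s$ with $sp>p-1$, there are solutions that are not $C^1$, for norms arbitrarily close to the Euclidean one. If instead the kernel is the standard one and the target carries a Schatten norm, there are solutions that are not Lipschitz.
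\end{abstract}

\maketitle

\section{Introduction}

Let $s\in(0,1)$ and $p>2$, and let $\|\cdot\|$ be a norm on $\Rn$ that is smooth away from the origin. This paper concerns the interior regularity of maps $u:\Rn\to\R^N$ that solve
\begin{equation}\label{sys}
(-\Delta_p)^su=f\quad\text{in }\Omega\subset\Rn,
\end{equation}
where
\[
(-\Delta_p)^su(x)={\rm PV}\int_{\Rn}|u(x)-u(y)|^{p-2}\big(u(x)-u(y)\big)\frac{dy}{\|x-y\|^{n+sp}}
\]
and $|\cdot|$ is the Euclidean norm. For $\|\cdot\|=|\cdot|$ this is the usual fractional $p$-Laplace system. In general it is the Euler--Lagrange system of the anisotropic Gagliardo energy of \cite{Lud}.

For $N=1$, Biswas and Topp \cite{BT} proved that a bounded $f$ gives $u\in C^{0,\min\{1,sp/(p-1)\}}_\loc$ whenever $sp\ne p-1$. Their class of kernels contains ours. They also asked for a fractional counterpart of the $C^{1,\alpha}$ theorem of Ural'tseva \cite{Ur} and Uhlenbeck \cite{Uh}. For scalar solutions and the Euclidean kernel, such a theorem is now available when $2\le p<\frac2{1-s}$ \cite{GJS}, and for bounded solutions when $p<2$ and $sp>p-1$ \cite{Zh}.

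Uhlenbeck's theorem, however, is a theorem about systems. The arguments of \cite{BT,GJS} rest on the order structure of $\R$ and do not apply to \eqref{sys} when $N\ge2$. We show that for systems the answer depends on the parameters. The first result is positive.

\begin{thm}\label{T1}
There is $\gamma_n>0$, depending only on $n$, with the following property. Let $N\ge1$ and $p>2$, and assume that
\[
{\rm(A)}\quad \frac{n+sp}{p-2}<\frac12\qquad\text{or}\qquad{\rm(B)}\quad\frac{sp}{p-2}<\gamma_n .
\]
Let $u$ be a weak solution of \eqref{sys}.
\begin{itemize}
\item[(i)] If $f\in L^\infty_\loc(\Omega)$, then $u\in C^{0,sp/(p-1)}_\loc(\Omega)$.
\item[(ii)] If $f$ is locally Lipschitz, then $u$ is locally Lipschitz.
\item[(iii)] If $f$ is smooth, in particular if $f=0$, then $u\in C^{i,\alpha}_\loc(\Omega)$ for all integers $i\ge0$ and all $\alpha\in(0,1)$ with $i+\alpha<p(1-s)-1$.
\end{itemize}
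\end{thm}

Condition (A) says that $s<\frac12$ and $p>\frac{2n+2}{1-2s}$. Neither condition involves $N$ or the norm. Each implies $p(1-s)-1>1$, so (iii) always gives a H\"older continuous gradient. Part (i) is the endpoint exponent of \cite{BT}.

The second result shows that no such theorem holds in the Lipschitz range $sp>p-1$ of \cite{BT}. Let $\bS\simeq\R^{20}$ be the space of traceless symmetric $6\times6$ matrices with the Frobenius product, and put
\[
g(x)=\frac{x\otimes x}{|x|}-\frac{|x|}6I\in\bS\qquad(x\in\R^6).
\]
On $\R^{26}=\R^6\times\bS$ define
\[
\|(z,w)\|_\tau=\Big((|z|^2+|w|^2)^3-\tau(\tr w^3)^2\Big)^{1/6}.
\]
On the unit sphere this is an analytic perturbation of the Euclidean norm. Hence there is $\bar\tau\in(0,1)$ such that it is a uniformly convex norm for $0\le\tau\le\bar\tau$.

\begin{thm}\label{T2}
For every $\tau_0\in(0,\bar\tau]$ there are $\eps>0$ and $p_0$ with the following property. If $p\ge p_0$ and $sp>p-1$, then for some $\tau\in(0,\tau_0)$ the map
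\[
U:\R^6\times\bS\to\bS,\qquad U(x,y)=\eps g(x)+y,
\]
is a weak solution of $(-\Delta_p)^sU=0$ in $\R^{26}$ for the norm $\|\cdot\|_\tau$. It is not differentiable at any point of $\{x=0\}$.
\end{thm}

Here the kernel is translation invariant, even, homogeneous and analytic away from the origin. By convexity, $U$ minimizes the energy among its compactly supported perturbations.

If we keep the standard kernel and change the norm of the target instead, even the Lipschitz bound fails. For a symmetric matrix $A$, define $\mathbf J(A)$ by applying $t\mapsto|t|^{p-2}t$ to its eigenvalues. This is the gradient of $\frac1p\tr|A|^p$, so it corresponds to the Schatten $p$-norm.

\begin{thm}\label{T3}
There is $p_0$ such that, if $p\ge p_0$ and $sp>p-1$, then for some $\gamma\in(s-\frac6p,1)$ the map $u(x)=|x|^{\gamma-1}g(x)$ belongs to $W^{s,p}_\loc(\R^6)\cap L^{p-1}_{sp}(\R^6)$ and satisfies
\[
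\iint\mathbf J\big(u(x)-u(y)\big)\cdot\big(\phi(x)-\phi(y)\big)\frac{dx\,dy}{|x-y|^{6+sp}}=0\qquad\text{for all }\phi\in C_c^\infty(\R^6;\bS).
\]
\end{thm}

These theorems do not settle every case. When both norms are Euclidean and neither (A) nor (B) holds, everywhere gradient regularity for \eqref{sys} remains open. Theorems \ref{T2} and \ref{T3} show that a proof valid for all parameters would have to use the Euclidean structure of both the domain and the target.

\subsection{Earlier work and the new ideas}
H\"older continuity of scalar solutions goes back to \cite{DKP}. Explicit exponents were obtained in \cite{BLS,GL,BDLMS}, and Lipschitz continuity in \cite{BT,BS}. Gradient estimates with a right-hand side appear in \cite{GJ}. Much less is known for systems. Local boundedness is proved in \cite{BDNS}, conformally invariant problems are treated in \cite{Sch}, and partial regularity for nonlocal systems of quadratic growth is developed in \cite{DMN}. We know of no earlier Lipschitz or $C^1$ theorem for \eqref{sys} with $p\ne2$ and $N\ge2$, and of no earlier counterexample. One warning comes from the limit $s\to1$. The limiting integrand $\int_{\mathbb S^{n-1}}|Du\,\omega|^pd\omega$ is not a function of $|Du|$ when $n,N\ge2$, so Uhlenbeck's structure is absent.

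Like \cite{BT}, we prove Theorem \ref{T1} by doubling variables in the manner of Ishii and Lions \cite{IL}. In the scalar case one compares the increments of $u$ at two points along the same displacement, and the monotonicity of $t\mapsto|t|^{p-2}t$ supplies a sign. For vectors that sign is lost. We compare instead the increments towards the \emph{same point} $y$. By the law of cosines, the resulting expression depends only on the sides of one triangle in the domain and one in the target. For H\"older exponents up to $\frac12$ it has a sign, exactly under (A) and up to a small error under (B). The threshold $\frac12$ is the one in Minty's extension theorem for Hilbert-valued H\"older maps \cite{Min}, although we do not use that theorem.

Maps like $g$ are classical in counterexamples for local convex functionals; see \cite{Nec,HLN,SY} and, for low dimensions, \cite{MS}. In those works the integrand is built to fit the map. In Theorem \ref{T2} the nonlinearity $|\xi|^{p-2}\xi$ is prescribed. The new device is the linear term $y$. It converts a perturbation of the norm of the domain into an anisotropy of the target, which a large power $p$ then amplifies.

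\subsection{Setting and notion of solution}
We write
\[
J(\xi)=|\xi|^{p-2}\xi,\qquad K(z)=\|z\|^{-n-sp},\qquad\delta u=u(x)-u(y).
\]
Balls $B_r(x)$ are taken with respect to $\|\cdot\|$. The tail space $L^{p-1}_{sp}(\Rn)$ consists of the measurable maps with
\[
T(u):=\Big(\int_{\Rn}\frac{|u(y)|^{p-1}}{(1+\|y\|)^{n+sp}}\,dy\Big)^{\frac1{p-1}}<\infty .
\]

\begin{defi}
A map $u\in W^{s,p}_\loc(\Omega;\R^N)\cap L^{p-1}_{sp}(\Rn)$ is a weak solution of \eqref{sys} if
\[
\frac12\iint J(\delta u)\cdot\delta\phi\;K(x-y)\,dx\,dy=\int f\cdot\phi\,dx\qquad\text{for all }\phi\in C_c^\infty(\Omega;\R^N).
\]
\end{defi}

By density, every $\phi\in W^{s,p}$ with compact support in $\Omega$ is admissible. Viscosity solutions are not available for systems. We replace them by an approximation in which the equation holds pointwise. Put $K_\eps(z)=(\|z\|+\eps)^{-n-sp}$.

\begin{prop}\label{P-app}
Let $u$ be a weak solution in $B_5$ with $f\in L^\infty(B_5)$, and let $f_\eps$ be the mollifications of $f$. For small $\eps>0$ there are maps $u_\eps$, continuous on $\bar B_3$ and equal to $u$ outside $\bar B_3$, such that
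\begin{equation}\label{reg}
\int_{\Rn}J\big(u_\eps(x)-u_\eps(y)\big)K_\eps(x-y)\,dy=f_\eps(x)\qquad\text{for all }x\in\bar B_3 .
\end{equation}
Moreover, $u_\eps\to u$ in $L^p(B_3)$ along a sequence $\eps\to0$.
\end{prop}

\begin{proof}
We use the standard inequalities, valid for $p\ge2$,
\[
(J(\xi)-J(\xi'))\cdot(\xi-\xi')\ge c|\xi-\xi'|^p,\qquad|\xi+\zeta|^p\ge|\xi|^p+pJ(\xi)\cdot\zeta+c|\zeta|^p .
\]
For $\phi\in L^p(B_3)$, extended by zero, let $[\phi]_\eps^p=\iint|\delta\phi|^pK_\eps$. Then $\|\phi\|_{L^p}\le C[\phi]_\eps$ uniformly in $\eps\le1$. The functional
\[
\phi\mapsto\frac1{2p}\iint\big(|\delta u+\delta\phi|^p-|\delta u|^p\big)K_\eps-\int f_\eps\cdot\phi
\]
is convex, continuous and coercive on $L^p(B_3)$. Let $\phi_\eps$ be its minimizer and put $u_\eps=u+\phi_\eps$. Then \eqref{reg} holds almost everywhere. The function
\[
(x,\xi)\mapsto\int J(\xi-u_\eps(y))K_\eps(x-y)\,dy
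\]
is continuous, and uniformly monotone in $\xi$. It therefore takes the value $f_\eps(x)$ at exactly one $\xi$, which depends continuously on $x$. This gives the continuous representative.

Testing \eqref{reg} with $\phi_\eps$ gives
\begin{equation}\label{app}
c[\phi_\eps]_\eps^p\le\int f_\eps\cdot\phi_\eps-\frac12\iint J(\delta u)\cdot\delta\phi_\eps\,K_\eps .
\end{equation}
We split the last integral into $B_4\times B_4$ and its complement. Since $u\in W^{s,p}(B_4)$ and $T(u)<\infty$, the right side is at most $C[\phi_\eps]_\eps$. Hence, along a sequence, $\phi_\eps\rightharpoonup\phi$ in $L^p(\Rn)$ and $\delta\phi_\eps K_\eps^{1/p}\rightharpoonup\delta\phi\,K^{1/p}$ in $L^p(\R^{2n})$. In particular $\phi\in W^{s,p}$ is admissible. In each of the two pieces the other factor converges strongly in $L^{p'}$, by dominated convergence. So the right side of \eqref{app} tends to $\int f\cdot\phi-\frac12\iint J(\delta u)\cdot\delta\phi\,K=0$.
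\end{proof}

Section \ref{S2} states the main estimate and sets up the doubling argument. Section \ref{S3} proves Theorem \ref{T1}. Section \ref{S4}, which is independent of both, proves Theorems \ref{T2} and \ref{T3}. The letters $c$ and $C$ denote positive constants whose value may change.

\section{The Ishii--Lions method for systems}\label{S2}

We fix the constants
\begin{equation}\label{const}
R=16(n+1)^2,\qquad\gamma_n=\frac{3^{-n}}{64\,nR},\qquad\nu=\frac{2(n+sp)}{p-2},\qquad m=n+2 .
\end{equation}
Thus (A) reads $\nu<1$. \emph{Case} (A) will mean that (A) holds, and \emph{case} (B) that (B) holds but (A) does not. Put $\gamma_*=\frac12$ in case (A) and $\gamma_*=\gamma_n$ in case (B). In both cases
\[
s<\frac12\qquad\text{and}\qquad\frac{sp}{p-2}<\gamma_*\le\frac12 .
\]
Let $\|f\|_0$ be the $L^\infty$ norm and $\|f\|_1$ the $C^{0,1}$ norm of $f$ on $B_5$.

\begin{thm}\label{T-main}
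Assume {\rm(A)} or {\rm(B)}. Let $\beta\in\{0,1\}$ and $\gamma=\min\{\gamma_*,\frac{sp+\beta}{p-1}\}$. Every weak solution of \eqref{sys} in $B_5$ with $\|f\|_\beta<\infty$ satisfies
\[
\|u\|_{C^{0,\gamma}(B_1)}\le C\Big(T(u)+\|f\|_\beta^{\frac1{p-1}}\Big),
\]
where $C$ depends only on $n$, $s$, $p$ and the norm.
\end{thm}

\subsection{General strategy}\label{S-strat}
By homogeneity and Proposition \ref{P-app}, it suffices to consider $v=u_\eps$ with
\begin{equation}\label{norm}
T(v)\le1,\qquad|f_\eps|\le1,\qquad|f_\eps(x)-f_\eps(x')|\le2\|x-x'\|^\beta\quad\text{in }\bar B_3 .
\end{equation}
Lemma \ref{L-bdd} below gives $|v|\le C$ in $B_2$. Put $D(x)=2-\|x\|$ and
\begin{equation}\label{L}
L=\max_{x,x'\in\bar B_2}\big(D(x)D(x')\big)^m\frac{|v(x)-v(x')|}{(\|x-x'\|+\eps)^\gamma}.
\end{equation}
We must bound $L$ independently of $\eps$. Let the maximum be attained at $(x_1,x_2)$. For $y\in\Rn$ and $i=1,2$ set
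\begin{equation}\label{not}
\begin{gathered}
a=\|x_1-x_2\|+\eps,\qquad b=|v(x_1)-v(x_2)|,\qquad\rho_i=\|y-x_i\|+\eps,\\
d_i=|v(y)-v(x_i)|,\qquad k_i=d_i^{p-2}\rho_i^{-n-sp},\qquad\cB=(d_2^2-d_1^2)(k_1-k_2).
\end{gathered}
\end{equation}
Note that $|\rho_1-\rho_2|\le a$ and $|d_1-d_2|\le b\le d_1+d_2$. With $v_i=v(x_i)$, the law of cosines gives
\[
2(v_1-v_2)\cdot(v_1-v(y))=d_1^2-d_2^2+b^2,\qquad2(v_1-v_2)\cdot(v_2-v(y))=d_1^2-d_2^2-b^2 .
\]
We subtract the equations \eqref{reg} at $x_1$ and $x_2$ and multiply by $2(v_1-v_2)$. This yields
\begin{equation}\label{id}
\int_{\Rn}\big[b^2(k_1+k_2)-\cB\big]\,dy=2(v_1-v_2)\cdot\big(f_\eps(x_1)-f_\eps(x_2)\big).
\end{equation}
This identity holds for any two points. Maximality will be used to show that $\cB$ cannot cancel the term $b^2(k_1+k_2)$.

Let $D_*=\min\{D(x_1),D(x_2)\}$. Since $v$ is bounded, $La^\gamma\le CD_*$, and so $a\le CL^{-1/\gamma}D_*$. Put $r_i=\rho_i/a$ and $r=\min\{r_1,r_2\}$. If $\rho_1\le D_*/2$, we compare the pair $(y,x_2)$ with $(x_1,x_2)$ in \eqref{L} and obtain
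\begin{equation}\label{max}
d_2^2\le b^2r_2^{2\gamma}\Big(1-\frac{\rho_1}{D_*}\Big)^{-2m}\le b^2r_2^{2\gamma}(1+\eta r_1),\qquad\text{where }\eta=\frac{C_0a}{D_*}
\end{equation}
and $C_0=C_0(n)\ge2$. The same holds with the indices exchanged.

Let $\kappa=\frac{1-\nu}4$ in case (A) and $\kappa=\frac12$ in case (B). Either $L$ is bounded by a constant of the required kind and we are done, or $L$ is so large that
\begin{equation}\label{eta}
a\le1,\qquad\eta\le\min\Big\{\gamma_n,\frac\kappa{3R}\Big\}.
\end{equation}
We assume \eqref{eta} and split $\Rn$ into
\[
\cD_1=\{r\le R\},\qquad\cD_2=\{R<r\le\kappa/\eta\},\qquad\cD_3=\{r>\kappa/\eta\}.
\]
On $\cD_1\cup\cD_2$ we have $\min\{\rho_1,\rho_2\}\le D_*/2$, so \eqref{max} is available there. Let $I_j$ be the integral of $b^2(k_1+k_2)-\cB$ over $\cD_j$. By \eqref{id} and \eqref{norm},
\begin{equation}\label{sum}
I_1+I_2+I_3\le4b\,a^\beta .
\end{equation}

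\subsection{Basic estimates}
The first lemma holds for any two points $x_1,x_2$ and any $\eps\ge0$. Since $\cB$ is symmetric in the indices, we may always assume $\rho_1\le\rho_2$.

\begin{lem}\label{L-alg}
Let $0<\rho_1\le\rho_2$ and $t=\rho_1/\rho_2$. If $\cB>0$, then
\begin{equation}\label{alg1}
0<d_2^2-d_1^2\le(1-t^\nu)\,d_2^2,\qquad0<k_1-k_2\le(1-t^{n+sp})\,k_1 .
\end{equation}
Consequently, whatever the sign of $\cB$,
\begin{equation}\label{alg2}
\cB\le C\,ab\,(d_1+d_2)^{p-1}\rho_1^{-n-sp-1}.
\end{equation}
\end{lem}

\begin{proof}
If $d_1\ge d_2$, then $k_1\ge k_2$ and $\cB\le0$. So $\cB>0$ forces $d_1<d_2$ and $k_1>k_2$. The latter inequality means $d_1^2>t^\nu d_2^2$, and the former gives $k_2\ge t^{n+sp}k_1$. This proves \eqref{alg1}. For \eqref{alg2}, use $d_2^2-d_1^2\le b(d_1+d_2)$ and $1-t\le a/\rho_2$.
\end{proof}

\begin{lem}\label{L-bdd}
Under \eqref{norm}, $|v|\le C$ in $B_2$, with $C$ independent of $\eps\le1$.
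\end{lem}

\begin{proof}
Let $x_0$ maximize $(3-\|x\|)^m|v(x)|$ on $\bar B_3$. We may assume that $D_0=3-\|x_0\|$ and $M=|v(x_0)|$ are positive. Put $e=v(x_0)/M$, $z=y-x_0$ and $\xi=v(x_0)-v(y)$.

If $\|z\|\le D_0/2$, maximality gives $|v(y)|^2-M^2\le h:=CM^2\|z\|/D_0$. Since $2Me\cdot\xi=M^2-|v(y)|^2+|\xi|^2$, we get
\[
e\cdot J(\xi)\ge\frac{|\xi|^{p-2}(|\xi|^2-h)}{2M}\ge-\frac{h^{p/2}}{2M}=-CM^{p-1}\Big(\frac{\|z\|}{D_0}\Big)^{p/2}.
\]
For every $y$ we also have $e\cdot J(\xi)\ge cM^{p-1}-C|v(y)|^{p-1}$, as one sees by treating $|v(y)|\le M/2$ and $|v(y)|>M/2$ separately.

Let $\varrho=\lambda D_0$ with $\lambda\le\frac12$. On $B_\varrho$ we have $K_\eps(z)\le(\varrho/\|z\|)^{n+sp}(\varrho+\eps)^{-n-sp}$. As $p/2>sp$,
\[
\int_{B_\varrho}\Big(\frac{\|z\|}{D_0}\Big)^{p/2}K_\eps\,dz\le C\lambda^{p/2}\varrho^n(\varrho+\eps)^{-n-sp}\le C\lambda^{p/2}\int_{B_\varrho^c}K_\eps\,dz .
\]
We now multiply \eqref{reg} at $x_0$ by $e$. We use the first lower bound on $B_\varrho$ and the second on $B_\varrho^c$, and fix $\lambda$ small. This gives
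\[
1\ge cM^{p-1}\int_{B_\varrho^c}K_\eps\,dz-C\varrho^{-n-sp}.
\]
The integral is bounded below, so $M^{p-1}\le CD_0^{-n-sp}$. Since $n+sp\le m(p-1)$, it follows that $D_0^mM\le C$.
\end{proof}

\section{The regular range}\label{S3}

We keep the notation of Section \ref{S-strat} and measure $I_1$ and $I_2$ against
\[
\cA=2^{-p}\,3^{-n-sp}\,|B_1|\,b^p(Ra)^{-sp}.
\]

\subsection{Technical lemmas}

\begin{lem}[The region $\cD_2$]\label{L-D2}
We have $I_2\ge4\kappa\cA$. In case {\rm(A)} the integrand is also nonnegative on $\cD_1$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{pt}
\cB\le(1-\kappa)\,b^2(k_1+k_2)\quad\text{on }\cD_2 .
\end{equation}
Let $y\in\cD_1\cup\cD_2$ with $\cB>0$ and $r=r_1\le r_2$. Then $t=r_1/r_2<1$ and $r_2-r_1\le1$. Hence
\[
r_2\le\frac1{1-t}\qquad\text{and}\qquad t\ge\frac r{1+r}.
\]

In case (A), convexity gives $t^{\nu-1}\ge1+(1-\nu)(1-t)$. This is equivalent to
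\[
1-t^\nu\le(1-t)\big(1-(1-\nu)t\big).
\]
Since $2\gamma\le1$, we have $r_2^{2\gamma}\le1/(1-t)$. Also $\eta(1+r)\le2\kappa$ by \eqref{eta}. Therefore \eqref{alg1} and \eqref{max} yield
\[
d_2^2-d_1^2\le b^2(1+\eta r)\Big(1-4\kappa\frac r{1+r}\Big)\le b^2\Big(1-2\kappa\frac r{1+r}\Big).
\]
It follows that $\cB\le b^2(k_1+k_2)$ on $\cD_1$, and that \eqref{pt} holds.

In case (B) we have $sp\le(p-2)/4$. So $n+sp\le n+1$ if $p\le4$, and $\nu\le n+1$ if $p\ge4$. In either situation, Bernoulli's inequality gives
\[
(1-t^\nu)(1-t^{n+sp})\le(n+1)(1-t)\le\frac{n+1}{r_2}.
\]
On $\cD_2$, \eqref{max} gives $d_2^2\le2b^2r_2^{1/2}$. By \eqref{alg1}, $\cB\le2(n+1)R^{-1/2}b^2k_1=\frac12b^2k_1$, and \eqref{pt} follows.

Now consider the shell $(R+2)a\le\|y-x_1\|\le(3R-2)a$. Its volume is at least $|B_1|(Ra)^n$. On it $R<r_1,r_2\le3R$, so it lies in $\cD_2$. Since $\max\{d_1,d_2\}\ge b/2$, we have $k_1+k_2\ge(b/2)^{p-2}(3Ra)^{-n-sp}$ there. Together with \eqref{pt} this proves the lemma.
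\end{proof}

\begin{lem}[The region $\cD_1$]\label{L-D1}
We have $I_1\ge-2\kappa\cA$.
\end{lem}

\begin{proof}
In case (A), $I_1\ge0$ by Lemma \ref{L-D2}. In case (B), let $y\in\cD_1$ with $r_1\le r_2$ and $\cB>0$. By \eqref{max}, \eqref{eta} and $2\gamma_nR\le1$,
\[
d_2^2-b^2\le b^2\big[(1+2\gamma r_1)(1+\eta r_1)-1\big]\le h:=4\gamma_nr_1b^2 .
\]
Hence
\[
\cB-b^2(k_1+k_2)\le(h-d_1^2)\,d_1^{p-2}\rho_1^{-n-sp}\le h^{p/2}\rho_1^{-n-sp}.
\]
We integrate over $\{\rho_1\le Ra\}$ and add the symmetric contribution. Using $\|y-x_1\|\le\rho_1$ and $p/2-sp\ge1$, we find
\[
-I_1\le2n|B_1|\,b^p(4\gamma_n)^{p/2}\int_0^{Ra}\Big(\frac\rho a\Big)^{p/2}\frac{d\rho}{\rho^{1+sp}}\le2n(4\gamma_nR)^{p/2}\,|B_1|\,b^p(Ra)^{-sp}.
\]
By \eqref{const} and $sp\le p/4$, we have $2n(4\gamma_nR)^{p/2}\le8^{-p/2}3^{-n}\le2^{-p}3^{-n-sp}$. Thus $I_1\ge-\cA=-2\kappa\cA$.
\end{proof}

\begin{lem}[The region $\cD_3$]\label{L-D3}
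We have $I_3\ge-C\,ab\,D_*^{-n-sp-1}$.
\end{lem}

\begin{proof}
On $\cD_3$ we have $\rho_i\ge\kappa D_*/C_0$, and hence $\rho_i\ge cD_*(1+\|y\|)$. Also $d_i\le C+|v(y)|$. Now integrate \eqref{alg2} and use $T(v)\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{T-main}}
We insert the three lemmas into \eqref{sum} and use $a\le1$. This gives
\[
c\,b^pa^{-sp}\le C\,b\,a^\beta D_*^{-n-sp-1}.
\]
Since $\gamma(p-1)\le sp+\beta$ and $n+sp+1\le m(p-1)$, we obtain $b\le Ca^\gamma D_*^{-m}$. Therefore $L\le C$. In particular,
\[
|u_\eps(x)-u_\eps(x')|\le C(\|x-x'\|+\eps)^\gamma\qquad\text{for }x,x'\in B_1 .
\]
Letting $\eps\to0$ along the sequence in Proposition \ref{P-app}, and recalling Lemma \ref{L-bdd}, we obtain the theorem. \qed

\subsection{Proof of Theorem \ref{T1}}
Part (i) follows from Theorem \ref{T-main} with $\beta=0$, by translation and scaling.

\smallskip
\emph{Proof of} (ii). Since $sp<p-2$, we have $\frac{sp+1}{p-1}>\frac{sp}{p-2}$. So Theorem \ref{T-main} with $\beta=1$ gives $u\in C^{0,\gamma}_\loc(\Omega)$ for some $\gamma$ with
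\begin{equation}\label{sub}
\gamma(p-2)>sp .
\end{equation}
The integral defining $(-\Delta_p)^su(x)$ then converges absolutely and is continuous in $\Omega$. So the equation holds pointwise, and \eqref{id} holds for $v=u$ and $\eps=0$ at any two points of $\Omega$.

We may assume that $u$ is not almost everywhere constant on $\Rn$. Then
\[
\mathfrak m(x)=\int|u(x)-u(y)|^{p-2}K(x-y)\,dy
\]
is positive and lower semicontinuous. Hence it is bounded below on compact subsets of $\Omega$.

Let $B_{2\varrho}(x_0)\Subset\Omega$ and $x_1,x_2\in B_\varrho(x_0)$. Let $\gamma'\in[\gamma,1]$ satisfy $2\gamma'<(\gamma-s)p$. For $y\in B_{2\varrho}(x_0)$ with $\rho_1\le\rho_2$, the bounds \eqref{alg1} give
\[
\cB\le C\rho_2^{2\gamma}\min\Big\{1,\frac a{\rho_2}\Big\}^2\rho_1^{\gamma(p-2)-n-sp}\le Ca^{2\gamma'}\rho_1^{(\gamma-s)p-2\gamma'-n},
\]
which is integrable. Outside $B_{2\varrho}(x_0)$ we use \eqref{alg2}. As $f$ is Lipschitz, \eqref{id} yields
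\[
\mathfrak m(x_1)\,b^2\le Ca^{2\gamma'}+Cab .
\]
Hence $u\in C^{0,\gamma'}_\loc(\Omega)$. We may take $\gamma'=\min\{1,\gamma+\frac14(\gamma(p-2)-sp)\}$. By \eqref{sub}, finitely many such steps reach the exponent $1$.

\smallskip
\emph{Proof of} (iii). For integers $j,l\ge0$ with $\omega:=p-1-sp-j-l>0$, put
\[
\Theta_{j,l}(x)=\int_{\Rn}D^jJ\big(u(x)-u(y)\big)\otimes D^lK(x-y)\,dy .
\]
We claim that, locally uniformly in $\Omega$,
\begin{equation}\label{tay0}
\Theta_{j,l}(x+h)=\Theta_{j,l}(x)+O(|h|^\alpha)\qquad\text{if }0<\alpha<\min\{\omega,1\},
\end{equation}
and that, if $1<\alpha<\min\{\omega,2\}$,
\begin{equation}\label{tay1}
\Theta_{j,l}(x+h)=\Theta_{j,l}(x)+\Theta_{j+1,l}(x)\big(u(x+h)-u(x)\big)+\Theta_{j,l+1}(x)h+O(|h|^\alpha).
\end{equation}

The function $(\xi,z)\mapsto D^jJ(\xi)\otimes D^lK(z)$ is homogeneous of degree $\omega-n$. It is of class $C^\alpha$ on $\{z\ne0\}$, because $p-1-j>\alpha$. Recall that $u$ is locally Lipschitz, and split the integrals into three regions.
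\begin{itemize}
\item The region $\|y-x\|\le2\|h\|$ contributes $O(|h|^\omega)$ to each term.
\item On $2\|h\|<\|y-x\|<\varrho$, with $\varrho$ small and fixed, the Taylor remainder is at most $C|h|^\alpha\|y-x\|^{\omega-n-\alpha}$.
\item On $\|y-x\|\ge\varrho$ it is at most $C|h|^\alpha(1+|u(y)|)^{p-1}(1+\|y\|)^{-n-sp}$.
\end{itemize}
Both bounds are integrable, which proves the claim.

We have $\Theta_{0,0}=f$ and $p-1-sp>1$. Moreover, the symmetric matrix $\Theta_{1,0}$ satisfies $\Theta_{1,0}\ge\mathfrak m\,I$. So \eqref{tay1} with $j=l=0$ shows that $u$ is differentiable, with
\[
Du=\Theta_{1,0}^{-1}\big(Df-\Theta_{0,1}\big).
\]
Whenever $\omega>1$, \eqref{tay1} then gives $D\Theta_{j,l}=\Theta_{j+1,l}Du+\Theta_{j,l+1}$. By induction, for $1\le i<p-1-sp$, the derivative $D^iu$ is a polynomial in $\Theta_{1,0}^{-1}$, the derivatives of $f$, and the $\Theta_{j,l}$ with $j+l\le i$. Now (iii) follows from \eqref{tay0}. \qed

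\section{Singular solutions in the range $sp>p-1$}\label{S4}

Throughout this section $p>2$ and $sp>p-1$, so that
\[
\sigma:=sp-p+2\in(1,2),\qquad\mu:=8-\sigma\in(6,7).
\]
The group $O(6)$ acts on $\bS$ by conjugation. The map $g$ is equivariant, Lipschitz, even and homogeneous of degree one. In particular it is not differentiable at $0$. Fix a unit vector $e\in\R^6$ and put
\[
\psi(x)=|x|^{-\mu}g(x),\qquad q(z)=\frac{g(e+z)-g(e)}{|z|},\qquad\Psi(z)=\psi(e+z)-\psi(e),
\]
with $q(0)=0$. If $z'$ is the component of $z$ orthogonal to $e$, then
\begin{equation}\label{Dg}
Dg(e)z=(e\cdot z)g(e)+e\otimes z'+z'\otimes e,\qquad|Dg(e)z|^2=\tfrac56(e\cdot z)^2+2|z'|^2 .
\end{equation}
In particular $|q|\le\sqrt2$.

In both constructions, symmetry reduces the system to the vanishing of one integral. For large $p$ that integral is dominated by the steepest increments of the map, and this lets us compute its sign. We then apply the intermediate value theorem.

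\subsection{Technical lemmas}
Let $\cM_+$ be the unit sphere of $\bS$, and let
\[
\cM_-=\Big\{\pm\sqrt{\tfrac65}\,\big(v\otimes v-\tfrac16I\big):v\in\R^6,\ |v|=1\Big\}.
\]
By Okumura's lemma \cite{Ok}, $\cM_-$ is exactly the set where $P(\theta)=(\tr\theta^3)^2$ attains its maximum on $\cM_+$.

\begin{lem}[Steepest increments of $g$]\label{L-geo}
Let $Q_+=\sqrt2$ and $Q_-=\sqrt{62/45}$. Then
\[
\sup\{\theta\cdot q(z):\theta\in\cM_\pm,\ z\in\R^6\}=Q_\pm .
\]
If $\theta_j\in\cM_\pm$ and $\theta_j\cdot q(z_j)\to Q_\pm$, then $z_j\to0$ and
\[
\liminf_{j\to\infty}\ \inf_{\mu\in[6,7]}\ \pm\frac{\theta_j\cdot\Psi(z_j)}{|z_j|}\ge\frac1{30}.
\]
\end{lem}

\begin{proof}
Put $h_\theta=\theta\cdot g$. We first show that $\max_{\theta\in\cM_\pm}|\nabla h_\theta(x)|=Q_\pm$ for $|x|=1$, and that $|h_\theta(x)|=H_\pm$ at every maximizer, where
\[
H_+=0,\qquad H_-^2=\frac{32}{135}.
\]
For $\cM_+$ this follows from \eqref{Dg}, since a maximizer lies in $Dg(x)(x^\perp)$, which is orthogonal to $g(x)$. For $\cM_-$, put $\xi=(v\cdot x)^2$. Then
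\[
h_\theta^2=\tfrac65\big(\xi-\tfrac16\big)^2,\qquad|\nabla h_\theta|^2=\tfrac65\Big[\big(\xi-\tfrac16\big)^2+4\xi(1-\xi)\Big]=\tfrac65\Big[\tfrac{31}{27}-3\big(\xi-\tfrac{11}{18}\big)^2\Big],
\]
and the maximum occurs at $\xi=\frac{11}{18}$. This also proves the first assertion of the lemma.

We drop the sign $\pm$ from the notation and note that $H<Q$. Pass to a subsequence with $\theta_j\to\theta$ and $z_j/|z_j|\to\hat z$, and write $h=h_\theta$.

Suppose that $|z_j|\to\infty$. Then $q(z_j)\to g(\hat z)$, so $h(\hat z)=Q$. By Euler's identity $|\nabla h(\hat z)|\ge Q$. This forces $H=Q$, which is false.

Suppose that $z_j\to z\ne0$. Then $\nabla h=Q\hat z$ along the segment $[e,e+z]$, away from the origin. By Euler's identity, $|\hat z\cdot x|/|x|=H/Q<1$ along it. This is impossible on a segment parallel to $\hat z$.

Hence $z_j\to0$ and $\nabla h(e)=Q\hat z$. In particular $e\cdot\hat z=h(e)/Q$. Uniformly in $\mu$,
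\[
\frac{\theta_j\cdot\Psi(z_j)}{|z_j|}\to\nabla h(e)\cdot\hat z-\mu(e\cdot\hat z)h(e)=\frac{Q^2-\mu H^2}Q .
\]
For $\cM_+$ this equals $\sqrt2$. For $\cM_-$ it is at most $\big(\frac{62}{45}-\frac{64}{45}\big)/Q_-<-\frac1{30}$.
\end{proof}

We now turn to $U(x,y)=\eps g(x)+y$. For $Z=(z,w)\in\R^6\times\bS$ put
\[
V(Z)=\eps\big(g(e+z)-g(e)\big)+w,\qquad\Theta(Z)=\frac{|V(Z)|}{\|Z\|_\tau},\qquad\cO=\{Z:|e+z|>1\},
\]
and define
\begin{equation}\label{I}
\cI(\tau)=\int_\cO J(V)\cdot\Psi(z)\,\|Z\|_\tau^{-26-sp}\,dZ=\int_\cO\Theta^{p-2}\,V\cdot\Psi(z)\,\|Z\|_\tau^{-26-\sigma}\,dZ .
\end{equation}
On $\cO$ we have $|\Psi(z)|\le C\min\{1,|z|\}$. Since $1<\sigma<2$, the integral converges absolutely and is continuous in $\tau$.

\begin{lem}[Reduction to one integral]\label{L-red}
If $\cI(\tau)=0$, then $U$ is a weak solution of $(-\Delta_p)^sU=0$ in $\R^{26}$ for the norm $\|\cdot\|_\tau$.
\end{lem}

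\begin{proof}
The map $U$ is Lipschitz, and it lies in the tail space because $sp>p-1$. Let $\phi\in C_c^\infty(\R^{26};\bS)$ and $\varphi(x)=\int\phi(x,y)\,dy$. The increments of $U$ do not depend on $y$. So $\iint J(\delta U)\cdot\delta\phi\,K$ equals
\[
\cT(\varphi)=\int_{\R^6}\int_{\R^{26}}J\big(\eps(g(x+z)-g(x))+w\big)\cdot\big(\varphi(x+z)-\varphi(x)\big)\|Z\|_\tau^{-26-sp}\,dZ\,dx ,
\]
and this integral converges absolutely.

The norm is $O(6)$-invariant. Hence $\cT$ is unchanged when $\varphi$ is replaced by $O^T\varphi(O\,\cdot)\,O$. Averaging over $O(6)$, we may assume that $\varphi$ is equivariant. An element of $\bS$ fixed by the stabilizer of $x\ne0$ is a multiple of $g(x)$, and only $0$ is fixed by all of $O(6)$. Therefore $\varphi(x)=\chi(|x|)g(x)$, where $\chi$ is bounded and has bounded support.

The integrand is invariant under $(x,Z)\mapsto(x+z,-Z)$. So $\cT(\varphi)$ is twice the integral over $\{|x+z|>|x|\}$. We use polar coordinates in $x$, rotate so that $x=re$, and replace $Z$ by $rZ$. For fixed $Z$, the integral in $r$ is
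\[
\int_0^\infty r^{\mu-1}\big[\chi(r|e+z|)\,g(e+z)-\chi(r)\,g(e)\big]\,dr=\Psi(z)\int_0^\infty r^{\mu-1}\chi(r)\,dr .
\]
Thus $\cT(\varphi)$ is a multiple of $\cI(\tau)$.
\end{proof}

Let $\Theta^*=\sup_{Z\ne0}\Theta(Z)$. The increment $V(Z)$ is an average of $DU\cdot Z$ along a segment. By equivariance and homogeneity, the operator norm of $DU$ is the same at all points with $x\ne0$. Hence
\begin{equation}\label{Th}
\Theta^*=\max_{Z\ne0}\frac{|DU(e,0)Z|}{\|Z\|_\tau}.
\end{equation}
In the next two lemmas $\tau\in\{0,\tau_0\}$. The upper sign refers to $\tau=0$ and the lower sign to $\tau=\tau_0$.

\begin{lem}[Steepest increments of $U$]\label{L-near}
Let $\eps$ be small, depending only on $\tau_0$. Then the set $E=\{\Theta>\exp(-\eps^3)\Theta^*\}$ is bounded, and
\[
\pm V(Z)\cdot\Psi(z)\ge c|Z|^2\qquad\text{for all }Z\in E\text{ and }\mu\in[6,7],
\]
with $c=c(\eps,\tau_0)>0$.
\end{lem}

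\begin{proof}
Put $\lambda(\theta)=1-\tau P(\theta)$ on $\cM_+$. Its minimum $\lambda^*$ is attained exactly on $\cM_\pm$. Taking $z=0$ shows that $\Theta^*\ge(\lambda^*)^{-1/6}\ge1$. If $w=0$, then $\Theta\le\sqrt2\eps$. So $w\ne0$ on $E$. With $\theta=w/|w|$ and $t=|z|/|w|$,
\[
\Theta=\frac{|\theta+\eps t\,q(z)|}{\big((1+t^2)^3-\tau P(\theta)\big)^{1/6}}\le(\lambda^*)^{-1/6}\,\frac{1+\sqrt2\,\eps t}{\sqrt{1+t^2}}.
\]
It follows that $t\le C\eps$ on $E$. Writing $t=\eps S$, we have for bounded $S$
\begin{equation}\label{exp}
\log\Theta=-\tfrac16\log\lambda(\theta)+\eps^2\Big(S\,\theta\cdot q(z)-\frac{S^2}{2\lambda(\theta)}\Big)+O(\eps^4).
\end{equation}
By Lemma \ref{L-geo}, this gives
\[
\log\Theta^*\ge-\tfrac16\log\lambda^*+\tfrac12\eps^2\lambda^*Q_\pm^2-C\eps^4 .
\]

Take any sequence $\eps_j\to0$ and any points $Z_j$ in the corresponding sets $E$. By \eqref{exp}, $\lambda(\theta_j)\to\lambda^*$. So along a subsequence $\theta_j\to\theta\in\cM_\pm$. Since $\lambda(\theta_j)\ge\lambda^*$, \eqref{exp} also gives
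\[
\liminf_{j\to\infty}\Big(S_j\,\theta\cdot q(z_j)-\frac{S_j^2}{2\lambda^*}\Big)\ge\tfrac12\lambda^*Q_\pm^2 .
\]
As $\theta\cdot q\le Q_\pm$, this forces $S_j\to\lambda^*Q_\pm$ and $\theta\cdot q(z_j)\to Q_\pm$. Moreover $V(Z_j)/|w_j|\to\theta$.

The sequence was arbitrary. By Lemma \ref{L-geo}, for all small $\eps$ every $Z\in E$ therefore satisfies
\[
|z|\le1,\qquad c\eps|w|\le|z|\le C\eps|w|,\qquad\pm V\cdot\Psi(z)\ge\tfrac1{60}|z||w|.\qedhere
\]
\end{proof}

\begin{lem}[Sign of the integral]\label{L-sign}
Fix $\eps$ as in Lemma \ref{L-near}. There is $p_0$ such that $\cI(0)>0>\cI(\tau_0)$ whenever $p\ge p_0$ and $sp>p-1$.
\end{lem}

\begin{proof}
In this proof, constants do not depend on $p$ or $s$. Let $\Theta_0=\exp(-\eps^3)\Theta^*$ and fix $\Theta_1\in(\Theta_0,\Theta^*)$. Choose $R_0\ge1$ with $E\subset\{|Z|\le R_0\}$. We split the integral \eqref{I} into three parts.

\emph{The set $\cO\cap E$.} By \eqref{Th} and the symmetry $Z\mapsto-Z$, there is an open cone, truncated at some radius, that lies in $\cO\cap\{\Theta>\Theta_1\}$. By Lemma \ref{L-near}, this part multiplied by $\pm1$ is at least $c\,\Theta_1^{p-2}/(2-\sigma)$.

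\emph{The set $(\cO\setminus E)\cap\{|Z|\le R_0\}$.} Here $\Theta\le\Theta_0$ and $|V||\Psi|\le C|Z|^2$. So this part is at most $C\,\Theta_0^{p-2}/(2-\sigma)$ in absolute value.

\emph{The set $\cO\cap\{|Z|>R_0\}$.} Write $\mathbf 1_\cO\Psi(z)=-\psi(e)+\Psi_1(z)$. Then $|\Psi_1(z)|\le C/|z|$, so the term containing $\Psi_1$ is bounded by
\[
C\,\Theta_0^{p-2}\int_{|Z|>R_0}|Z|^{-26}|z|^{-1}\,dZ\le C\,\Theta_0^{p-2}.
\]
For the other term, note that
\[
\int_{|Z|>R_0}J(U(Z))\,\|Z\|_\tau^{-26-sp}\,dZ=0,
\]
because this integral is an $O(6)$-invariant element of $\bS$. We have $|V(Z)-U(Z)|\le C$ and $|U(Z)|/\|Z\|_\tau=\lim_{t\to\infty}\Theta(tZ)\le\Theta_0$. Hence
\[
|J(V(Z))-J(U(Z))|\le Cp\,(\Theta_0\|Z\|_\tau)^{p-2}\qquad\text{for }|Z|>R_0 .
\]
So the term containing $\psi(e)$ is at most $Cp\,\Theta_0^{p-2}$ in absolute value.

Altogether,
\[
\pm(2-\sigma)\,\cI\ge c\,\Theta_1^{p-2}-Cp\,\Theta_0^{p-2},
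\]
which is positive for large $p$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
By Lemma \ref{L-sign} and continuity, $\cI(\tau)=0$ for some $\tau\in(0,\tau_0)$. Lemma \ref{L-red} shows that $U$ is a weak solution for this norm. It is not differentiable on $\{x=0\}$, because $g$ is not differentiable at $0$. \qed

\subsection{Proof of Theorem \ref{T3}}
Now the exponent is the parameter. Let $p\ge7$, and put
\[
u_\gamma=|x|^{\gamma-1}g,\qquad\gamma_0=s-\frac6p>0,\qquad\gamma^*=sp-6-\gamma(p-1).
\]
For $\gamma\in[\gamma_0,1]$ define
\[
\cI(\gamma)=\int_{|e+z|>1}\mathbf J\big(u_\gamma(e+z)-u_\gamma(e)\big)\cdot\big(u_{\gamma^*}(e+z)-u_{\gamma^*}(e)\big)\frac{dz}{|z|^{6+sp}} .
\]
This integral converges absolutely and is continuous in $\gamma$. For $\gamma\in(\gamma_0,1]$, scaling shows that $u_\gamma\in W^{s,p}_\loc\cap L^{p-1}_{sp}$.

The argument of Lemma \ref{L-red} applies without the variable $w$. For $\varphi=\chi(|x|)g$, the integral in $r$ is now
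\[
\int_0^\infty r^{-\gamma^*}\chi(r|x|)\,g(x)\,dr=u_{\gamma^*}(x)\int_0^\infty r^{-\gamma^*}\chi(r)\,dr,
\]
which converges because $\gamma^*\le\gamma_0<1$. So $u_\gamma$ solves the equation if $\cI(\gamma)=0$.

For $\gamma=\gamma_0$ we have $\gamma^*=\gamma_0$. The integrand is then nonnegative, and $\cI(\gamma_0)>0$. It remains to show that $\cI(1)<0$ for large $p$.

For $\gamma=1$ we have $u_{\gamma^*}=\psi$. Let $\ell_i(z)$ and $v_i(z)$ be the eigenvalues and orthonormal eigenvectors of $q(z)$. Then
\[
\cI(1)=\int_{|e+z|>1}\sum_{i=1}^6|\ell_i|^{p-2}\ell_i\,\big(v_i\cdot\Psi(z)v_i\big)\frac{dz}{|z|^{5+\sigma}} .
\]
For $A\in\bS$ we have $v\cdot Av=(v\otimes v-\frac16I)\cdot A$. So Lemma \ref{L-geo} for $\cM_-$ shows that $\ell^*:=\sup_{i,z}|\ell_i(z)|$ equals $\sqrt{5/6}\,Q_-$, and that this value is approached as $z\to0$. It also provides $\ell_0<\ell^*$ such that
\[
|\ell_i(z)|>\ell_0\quad\Longrightarrow\quad|z|\le1\quad\text{and}\quad\ell_i\,v_i\cdot\Psi(z)v_i\le-c|z| .
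\]
Fix $\ell_1\in(\ell_0,\ell^*)$. We estimate three parts, as in Lemma \ref{L-sign}.
\begin{itemize}
\item The terms with $|\ell_i|>\ell_0$ contribute at most $-c\,\ell_1^{p-2}/(2-\sigma)$. Indeed $\max_i|\ell_i|>\ell_1$ on a truncated open cone contained in $\{|e+z|>1\}$.
\item The other terms contribute at most $C\ell_0^{p-2}/(2-\sigma)$ on $\{|z|\le1\}$.
\item The region $\{|z|>1\}$ contributes at most $Cp\,\ell_0^{p-2}$. Here we use the same splitting of $\Psi$, and the fact that $\int_{|z|>1}\mathbf J(g(z))|z|^{-6-sp}dz$ is a multiple of $I$ and hence orthogonal to $\psi(e)$. We also use the inequality
\[
|\mathbf J(A)-\mathbf J(A')|\le(p-1)M^{p-2}|A-A'|
\]
for symmetric matrices of operator norm at most $M$, with $A=|z|q(z)$, $A'=g(z)$ and $M=\ell_0|z|$.
\end{itemize}
Thus $\cI(1)<0$ for $p\ge p_0$, and $\cI(\gamma)=0$ for some $\gamma\in(\gamma_0,1)$. \qed

\end{document}
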